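\documentclass{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\arccot}{\operatorname{arccot}}

\title[Closed Hypersurfaces of Prescribed Curvature]{Closed Strictly Convex Hypersurfaces of Prescribed Curvature in the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the problem of finding a closed strictly convex hypersurface in $\Sp^{n+1}$ whose curvature $f(\kappa)$ is a given positive function $\psi$, with no barrier or symmetry assumption. For odd $n$ we prove that it is solvable for every $\psi$. For even $n$ we prove that no real analytic curvature function other than the Gauss curvature has this property. Consequently the Minkowski type problem $H_k(\kappa)=\psi(\nu)$ in the sphere is solvable for every $\psi$ if and only if $n$ is odd or $k=n$.
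\end{abstract}

\maketitle

\section{Introduction}

Our ambient space is the unit sphere $\Sp^{n+1}\subset\R^{n+2}$, $n\ge2$. A smooth closed connected hypersurface $\Sigma\subset\Sp^{n+1}$ is called strictly convex if its principal curvatures $\kappa=(\kappa_1,\dots,\kappa_n)$ are everywhere positive. By a theorem of do Carmo--Warner \cite{dCW}, such a hypersurface is embedded and bounds a convex body $\Omega$ lying in an open hemisphere. We write $X$ for its position vector and $\nu$ for its outward unit normal. Both take values in $\Sp^{n+1}$. As usual $\sigma_k$ is the $k$th elementary symmetric function, $H_k=\sigma_k/\binom nk$, and $\one=(1,\dots,1)$.

Let $f$ be a symmetric function of $n$ variables. The question we answer is whether \emph{every} smooth positive function $\psi$ on $\Sp^{n+1}$ admits a closed strictly convex hypersurface with
\begin{equation}\label{eq:main}
f(\kappa[\Sigma])=\psi(X).
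\end{equation}
Through polarity, \eqref{eq:main} contains the Minkowski type problem
\begin{equation}\label{eq:mink}
H_k(\kappa[\Sigma])=\psi(\nu),\qquad 1\le k\le n.
\end{equation}

In $\R^{n+1}$, equation \eqref{eq:mink} is the Minkowski problem when $k=n$, and for general $k$ it goes back to Alexandrov and Chern. Guan--Guan \cite{GG} solved it for functions invariant under a fixed point free group, and Sheng--Trudinger--Wang \cite{STW} solved it up to an exponential factor. In the sphere, \eqref{eq:main} was studied under barrier conditions by Gerhardt \cite{Ger96}, Barbosa--Lira--Oliker \cite{BLO} and Li--Oliker \cite{LO}. Gerhardt \cite{Ger07} then solved \eqref{eq:mink}, for a class of curvature functions containing the $H_k$, when $\psi$ is invariant under a group of isometries whose only fixed points are two antipodal points. For the Gauss curvature the symmetry assumption was removed by Guang--Li--Wang \cite{GLW}, who proved by a min-max argument that $H_n(\kappa)=\psi(X)$ has a closed strictly convex solution for every smooth $\psi>0$. For $k<n$ their functional has no counterpart, and to our knowledge it has remained open whether the symmetry assumption can be dropped.

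We work with the convex curvature functions of \cite{Smith}. Thus $f$ is smooth and symmetric in $\Gamma_n^+=\{\lambda\in\R^n:\lambda_i>0\}$, continuous on its closure, and
\begin{gather}
f_i=\partial f/\partial\lambda_i>0\quad\text{in }\Gamma_n^+,\label{eq:f1}\\
f\text{ is concave in }\Gamma_n^+,\label{eq:f2}\\
f>0\ \text{ in }\Gamma_n^+,\qquad f=0\ \text{ on }\partial\Gamma_n^+,\label{eq:f3}\\
f\text{ is homogeneous of degree one},\qquad f(\one)=1.\label{eq:f4}
\end{gather}
The quotients $(H_n/H_{n-k})^{1/k}$, $1\le k\le n$, belong to this class \cite{Smith}, and so do their convex combinations and weighted geometric means.

Our first result is a curvature estimate which needs no information on the size or position of $\Sigma$.

\begin{thm}\label{thm:est}
Assume \eqref{eq:f1}--\eqref{eq:f4}. Every closed strictly convex solution of \eqref{eq:main} satisfies
\[0<K_0^{-1}\le\kappa_i\le K_0\quad\text{on }\Sigma,\]
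where $K_0$ depends only on $n$, $f$, $\inf\psi$ and $\|\psi\|_{C^2}$.
\end{thm}

It leads to the following existence theorem.

\begin{thm}\label{thm:exist}
Assume \eqref{eq:f1}--\eqref{eq:f4}. Let $\mathfrak G$ be a subgroup of $O(n+2)$ whose space of fixed vectors $V\subset\R^{n+2}$ has odd dimension. Then for every smooth positive $\mathfrak G$-invariant $\psi$, equation \eqref{eq:main} has a smooth closed strictly convex $\mathfrak G$-invariant solution. In particular:
\begin{enumerate}
\item[(i)] if $n$ is odd, \eqref{eq:main} is solvable for every smooth positive $\psi$;
\item[(ii)] if $n$ is even, \eqref{eq:main} is solvable whenever $\psi$ is invariant under an orientation reversing isometry.
\end{enumerate}
\end{thm}

The symmetry assumed in \cite{Ger07} is the case $\dim V=1$. The parity condition in (i) cannot be removed.

\begin{thm}\label{thm:non}
Assume \eqref{eq:f1}--\eqref{eq:f4} and let $n$ be even. Suppose that the Taylor series of $f$ at $\one$ differs from that of $H_j^{1/j}$ for each $j=1,\dots,n$. Then for every constant $c>0$ there are a polynomial $\varphi$ on $\R^{n+2}$ and $\epsilon_0>0$ such that \eqref{eq:main} has no closed strictly convex solution for
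\[\psi=c\,(1+\epsilon\varphi),\qquad 0<|\epsilon|<\epsilon_0.\]
Moreover, the smooth positive $\psi$ for which there is no such solution form an open set in the $C^2$ topology.
\end{thm}

Together these theorems settle the question for all real analytic $f$.

\begin{cor}\label{cor:main}
\textup{(a)} Let $f$ be real analytic in $\Gamma_n^+$ and satisfy \eqref{eq:f1}--\eqref{eq:f4}. Equation \eqref{eq:main} has a closed strictly convex solution for every smooth positive $\psi$ if and only if $n$ is odd or $f=H_n^{1/n}$.

\textup{(b)} Equation \eqref{eq:mink} has a closed strictly convex solution for every smooth positive $\psi$ if and only if $n$ is odd or $k=n$.
\end{cor}

Solvability for the Gauss curvature in even dimensions is the theorem of \cite{GLW}, which we use nowhere else. We do not decide the case where $n$ is even and $f$ is not analytic and agrees with some $H_j^{1/j}$ to infinite order at $\one$.

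The method starts from Sui's treatment \cite{Sui} of the Dirichlet problem in space forms. There the substitution $u=\cot\rho$ turns strict convexity into the Euclidean condition $\nabla'^2u+uI>0$, the curvature operator increases when the ambient metric is deformed from flat to spherical, and existence follows from a continuity process and the degree of Y.~Y.~Li \cite{Li}. We use all three ideas. In particular, the monotonicity reduces our $C^0$ and $C^1$ estimates to Euclidean convexity. A closed hypersurface has no preferred pole for the polar coordinates, so we make the pole one of the unknowns, and the degree becomes an Euler characteristic. That the Euler characteristic counts closed solutions was found by M.~Schneider \cite{SchM} for curves in $\Sp^2$, and by Rosenberg--Smith \cite{RS} for several curvature problems in higher dimensions. The value of the degree in Theorem \ref{thm:exist}(i) is the one their theory predicts. Our construction is direct and allows symmetry groups.

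The main novelty is Theorem \ref{thm:non}. The vanishing of a degree does not exclude solutions, and the integral identities of Kazdan--Warner type \cite{KW} give no obstruction here at first order. We take $\psi$ invariant under the Hopf action, so that there is one more equation than there are unknowns. We then show that the extra equation is independent of the others, unless $f$ agrees with some $H_j^{1/j}$ to infinite order. This step tests the equation with rapidly oscillating functions, in the way null Lagrangians are characterized in \cite{BCO}.

Section 2 rewrites \eqref{eq:main} as an equation on an equator. Section 3 contains the a priori estimates. Existence is proved in Section 4 and nonexistence in Section 5.

\section{Strictly convex hypersurfaces in $\Sp^{n+1}$ and reformulation of equation \eqref{eq:main}}

For $p\in\Sp^{n+1}$ let $S_p=\Sp^{n+1}\cap p^\perp$. This is a unit $n$-sphere, with covariant derivative $\nabla'$, Laplacian $\Delta'$ and volume element $dz$. Let $\Pi_0$ and $\Pi_1$ be the $L^2$ projections onto the constants and onto the linear functions on $S_p$. We identify a linear function $\langle\xi,z\rangle$ with the vector $\xi\in p^\perp$. Put
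\[B[u]=\nabla'^2u+uI.\]
Then $\operatorname{tr}B[u]=(\Delta'+n)u$, and $B$ annihilates linear functions.

\subsection{Radial graphs}

A function $u>0$ on $S_p$ defines the radial graph $\rho=\arccot u$ about the pole $p$. Its position vector and outward normal are
\begin{equation}\label{eq:Xnu}
X=\frac{up+z}{\sqrt{1+u^2}},\qquad \nu=\frac{-p+uz+\nabla'u}{\sqrt{1+u^2+|\nabla'u|^2}}.
\end{equation}
For $t\in[0,1]$ set
\[w_t=\sqrt{1+\frac{|\nabla'u|^2}{u^2+t^2}},\qquad \Lambda_t=w_t\Big(I+\frac{\nabla'u\otimes\nabla'u}{u^2+t^2}\Big).\]
Differentiating \eqref{eq:Xnu}, or using \cite[Sections 2 and 6]{Sui}, one finds that the area element is $dA=(1+u^2)^{-n/2}w_1\,dz$ and that the principal curvatures are the eigenvalues of
\begin{equation}\label{eq:A}
A[u]=\Lambda_1^{-1/2}B[u]\,\Lambda_1^{-1/2}.
\end{equation}
So the graph is strictly convex exactly when $B[u]>0$. Central projection $X\mapsto X/\langle X,p\rangle-p$ carries it to the Euclidean radial graph $z/u(z)$ in $p^\perp$. The principal curvatures of the latter are the eigenvalues of $\Lambda_0^{-1/2}B[u]\Lambda_0^{-1/2}$. Since $\Lambda_0\ge\Lambda_1\ge I$, we obtain the following form of the monotonicity in \cite[Section 6]{Sui}.

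\begin{lemma}\label{lem:mono}
If $B[u]>0$, then at each point the largest principal curvature of the Euclidean graph is at most that of the spherical graph.
\end{lemma}

Let $F(A)=f(\lambda(A))$, where $\lambda(A)$ are the eigenvalues of $A$, and put
\[G[u]=F(A[u]),\qquad G^{ij}[u]=\partial G/\partial u_{ij}.\]
By \eqref{eq:f1} and \eqref{eq:f2}, $G$ is elliptic and concave in $\nabla'^2u$ where $B[u]>0$. For a constant $c>0$ and $v$ small in $C^{2,\alpha}$, \eqref{eq:A} and \eqref{eq:f4} give
\begin{equation}\label{eq:lin}
\begin{aligned}
c^{-1}A[c(1+v)]&=I+B[v]+O(\|v\|_{C^{2,\alpha}}^2),\\
c^{-1}G[c(1+v)]&=1+\tfrac1n(\Delta'+n)v+O(\|v\|_{C^{2,\alpha}}^2),
\end{aligned}
\end{equation}
with remainders measured in $C^\alpha$.

\subsection{Choice of the pole}

Let $\Sigma=\partial\Omega$ be closed and strictly convex. Its centroid is the unit vector in the direction of $\int_\Omega X$. Since $\Delta X=-(n+1)X$ on $\Sp^{n+1}$,
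\begin{equation}\label{eq:cent}
(n+1)\int_\Omega X=-\int_\Sigma\nu\,dA.
\end{equation}

\begin{lemma}\label{lem:cent}
The hypersurface $\Sigma$ is the graph of a smooth function $u>0$ about its centroid. For a graph about an arbitrary pole $p$, the pole is the centroid if and only if
\[\Pi_1\Phi(u)=0,\qquad\text{where }\ \Phi(u)=\int_0^{\arccot u}\sin^{n+1}r\,dr.\]
\end{lemma}

\begin{proof}
The vector $\int_\Omega X$ lies in the interior of the convex cone over $\Omega$, so the centroid is an interior point of $\Omega$. For $x\in\Omega$ we have $\langle\nu(y),x\rangle<0$ at all $y\in\Sigma\setminus\{x\}$. By \eqref{eq:cent}, $\Omega$ therefore lies in the open hemisphere about its centroid. This proves the first claim. In polar coordinates about $p$, the component of $\int_\Omega X$ along $p$ is positive and its component in $p^\perp$ is $\int_{S_p}\Phi(u)z\,dz$. This proves the second.
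\end{proof}

\begin{defn}
A pair $(p,u)$ with $u\in C^4(S_p)$ is a \emph{centered solution} if $u>0$, $B[u]>0$ and
\begin{equation}\label{eq:sys}
G[u]=\psi(X),\qquad \Pi_1\Phi(u)=0.
\end{equation}
\end{defn}

Centered solutions are smooth by Schauder theory. By Lemma \ref{lem:cent} they are in one-to-one correspondence with the closed strictly convex solutions of \eqref{eq:main}.

\section{Global curvature estimates}

In this section $C$ and $c_0$ denote positive constants depending only on $n$, $f$, $\inf\psi$ and $\|\psi\|_{C^2}$.

\begin{proof}[Proof of Theorem \ref{thm:est}]
Let the largest principal curvature attain its maximum over $\Sigma$ at $x_0$. Choose an orthonormal frame in which $h_{ij}=\kappa_i\delta_{ij}$ at $x_0$, with $\kappa_1$ the largest. Then $\nabla_{ii}h_{11}\le0$ at $x_0$ for each $i$. The Gauss and Codazzi equations give
\[\nabla_{ii}h_{11}=\nabla_{11}h_{ii}+(\kappa_1-\kappa_i)(1+\kappa_1\kappa_i).\]
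Differentiating \eqref{eq:main} twice and using the concavity of $F$, we get
\[\sum f_i\nabla_{11}h_{ii}\ge\nabla_{11}\psi=\bar\nabla_{11}\psi-\kappa_1\bar\nabla_\nu\psi,\]
where $\bar\nabla$ is the connection of $\Sp^{n+1}$. Hence at $x_0$
\begin{equation}\label{eq:simons}
\sum_i f_i\,(\kappa_1-\kappa_i)(1+\kappa_1\kappa_i)\le|\bar\nabla^2\psi|+\kappa_1|\bar\nabla\psi|.
\end{equation}
Each term on the left is nonnegative.

Suppose there is no upper bound. Then there are solutions, with uniform bounds on the data, whose curvature vectors $\kappa^{(j)}$ at such points satisfy $\kappa^{(j)}_1\to\infty$. After passing to a subsequence, each index $i$ is of one of two types for all $j$.
\begin{itemize}
\item If $\kappa_i\le\kappa_1/2$, then \eqref{eq:simons} gives $f_i(1+\kappa_1\kappa_i)\le C$. So $f_i$ is bounded and $f_i\kappa_i\to0$.
\item If $\kappa_i>\kappa_1/2$, then Euler's identity $\sum f_l\kappa_l=\psi$ gives $f_i\le2\psi/\kappa_1\to0$.
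\end{itemize}
We may thus assume that $f_i(\kappa^{(j)})\to a_i\in[0,\infty)$, and for every $i$ either $a_i=0$ or $\kappa_i^{(j)}\to0$. By \eqref{eq:f2} and \eqref{eq:f4}, $f(\mu)\le\sum f_i(\kappa^{(j)})\mu_i$ for all $\mu\in\Gamma_n^+$. Letting $j\to\infty$ with $\mu$ fixed,
\[f(\mu)\le\sum a_i\mu_i\qquad\text{for all }\mu\in\Gamma_n^+.\]
Now take $\mu=\kappa^{(j)}$. This yields $f(\kappa^{(j)})\le\sum a_i\kappa_i^{(j)}\to0$, contradicting the lower bound for $\psi$. So $\kappa_i\le C$.

By \eqref{eq:f3}, the set $\{\lambda\in\overline{\Gamma_n^+}:\lambda_i\le C,\ f(\lambda)\ge\inf\psi\}$ is a compact subset of $\Gamma_n^+$. This gives the lower bound.
\end{proof}

\begin{lemma}\label{lem:const}
If $\psi$ is a constant $c$, the centered solutions are the pairs $(p,u)$ with $u\equiv c$.
\end{lemma}

\begin{proof}
By \eqref{eq:simons} the point $x_0$ is umbilic, so $\kappa_1(x_0)=c$. Hence $\kappa_i\le c$ everywhere. Then $f(\kappa)=c$ and \eqref{eq:f1} force $\kappa_i\equiv c$. So $\Sigma$ is a geodesic sphere of radius $\arccot c$, and its centroid is its center.
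\end{proof}

\begin{prop}\label{prop:C2}
Every centered solution satisfies
\[u\ge c_0,\qquad B[u]\ge c_0I,\qquad \|u\|_{C^{2,\alpha}(S_p)}\le C\]
for some uniform $\alpha\in(0,1)$. Moreover, $\|u\|_{C^5(S_p)}$ is bounded in terms of the same data and $\|\psi\|_{C^4}$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:est} and Lemma \ref{lem:mono}, the central projection of $\Omega$ is a Euclidean convex body whose boundary has principal curvatures at most $K_0$. By Blaschke's rolling theorem \cite[Section 3.2]{SchR} it is a union of closed balls of radius $1/K_0$. One of these balls contains the origin. It follows that $\Omega$ contains a geodesic ball $\Omega_0$ whose radius $r_0$ depends only on $K_0$.

Let $y$ be a unit vector with $\langle X,y\rangle\ge0$ on $\Omega$. The center $q$ of $\Omega_0$ satisfies $\langle q,y\rangle\ge\sin r_0$, so
\[\Big|\int_\Omega X\Big|\,\langle p,y\rangle=\int_\Omega\langle X,y\rangle\ge\int_{\Omega_0}\langle X,y\rangle\ge c_0.\]
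Taking $y=-\nu$ and using \eqref{eq:Xnu}, we obtain
\begin{equation}\label{eq:C1}
1+u^2+|\nabla'u|^2=\langle p,\nu\rangle^{-2}\le C.
\end{equation}

Next, \eqref{eq:A} gives $B[u]\ge K_0^{-1}\Lambda_1\ge K_0^{-1}I$. So the extension of $u-K_0^{-1}$ to $p^\perp$ which is homogeneous of degree one is convex. This means that for all $z,z_0\in S_p$
\[u(z_0)-\langle u(z)z+\nabla'u(z),z_0\rangle\ge K_0^{-1}(1-\langle z,z_0\rangle).\]
By \eqref{eq:Xnu} and \eqref{eq:C1} we deduce $-\langle\nu(z),X(z_0)\rangle\ge c_0(1-\langle z,z_0\rangle)$, and also $dA\ge c_0\,dz$. Integrating in $z$ and using \eqref{eq:cent}, we find $\langle p,X(z_0)\rangle\ge c_0$. Hence $u(z_0)\ge c_0$.

Now \eqref{eq:A}, \eqref{eq:C1} and Theorem \ref{thm:est} bound $\nabla'^2u$. The equation is therefore uniformly elliptic, and it is concave. The remaining bounds follow from the Evans--Krylov and Schauder estimates \cite[Chapters 6 and 17]{GT}.
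\end{proof}

\section{Existence}

We use the fixed point index of Granas \cite{Gra}. Let $\mathcal E$ be a metric absolute neighborhood retract (ANR) and $\mathcal O\subset\mathcal E$ an open set. Let $T:\mathcal O\to\mathcal E$ be continuous, with relatively compact image and compact fixed point set. Then an integer $\ind(T,\mathcal O)$ is defined, with the following properties.
\begin{enumerate}
\item[(I1)] It vanishes if $T$ has no fixed point, and it does not change when $\mathcal O$ is replaced by a smaller open set containing all the fixed points.
\item[(I2)] It is constant along homotopies with relatively compact image whose fixed points stay in a compact subset of $\mathcal O$.
\item[(I3)] If $T$ is a retraction of $\mathcal O$ onto a compact manifold $Y\subset\mathcal O$, then $\ind(T,\mathcal O)=\chi(Y)$.
\end{enumerate}
The last property combines the commutativity and normalization axioms.

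Let $\mathfrak G$, $V$ and $\psi$ be as in Theorem \ref{thm:exist}. The group $\mathfrak G$ acts on $S_p$ for each $p\in V\cap\Sp^{n+1}$. Define
\[\mathcal E=\{(p,u):\ p\in V\cap\Sp^{n+1},\ u\in C^4(S_p)\text{ is $\mathfrak G$-invariant}\}.\]
Fix $\beta\in C_c^\infty(-1,1)$ with $\beta(0)=1$, and extend $u$ to $\Sp^{n+1}$ by
\[\hat u(\sin\theta\,p+\cos\theta\,z)=\beta(\theta)u(z),\qquad|\theta|\le\pi/2.\]
The map $(p,u)\mapsto(p,\hat u)$ identifies $\mathcal E$ with a subset of the Banach space $V\times C^4(\Sp^{n+1})^{\mathfrak G}$. The map $(q,v)\mapsto(p,v|_{S_p})$, where $p=q/|q|$, retracts the open set $\{q\ne0\}$ onto $\mathcal E$. It is continuous because rotations act continuously on $C^4$. Hence $\mathcal E$ is an ANR.

For unit vectors $p,q\in V$ with $\langle p,q\rangle>0$, let $R_{p,q}$ be the rotation which takes $p$ to $q$ and fixes $\{p,q\}^\perp$ pointwise. It commutes with $\mathfrak G$. A sequence $(p_j,u_j)$ converges to $(p,u)$ in $\mathcal E$ exactly when $p_j\to p$ and $u_j\circ R_{p,p_j}\to u$ in $C^4(S_p)$.

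Consider the continuity process
\[\psi_t=1-t+t\psi,\qquad t\in[0,1].\]
By Proposition \ref{prop:C2} we can choose $C_1>1$ so large that all centered solutions in $\mathcal E$ for all $\psi_t$ lie in a compact subset of the open set
\[\mathcal O=\{(p,u)\in\mathcal E:\ u>C_1^{-1},\ B[u]>C_1^{-1}I,\ \|u\|_{C^4}<C_1\}.\]
For $(p,u)\in\mathcal O$ put $\mathcal F_t=G[u]-\psi_t(X)$ and
\[\xi_t=\Pi_1\mathcal F_t,\qquad \mathcal M_t=(I-2\Pi_0-\Pi_1)\mathcal F_t+\Pi_1\Phi(u).\]
By invariance, $\xi_t\in V\cap p^\perp$. The pair $(p,u)$ is a centered solution for $\psi_t$ if and only if $\xi_t=0$ and $\mathcal M_t=0$.

Following \cite{Li}, we make the equation quasilinear by applying a second order operator to it. Let
\[D=\Delta'-1,\qquad L_u=G^{ij}[u]\nabla'_{ij}-1.\]
By the maximum principle and Schauder theory these are isomorphisms $C^{2,\alpha}\to C^\alpha$, with inverses bounded uniformly on $\mathcal O$. In the expression
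\[\mathcal R_t=L_uDu-D\mathcal M_t\]
the fourth derivatives of $u$ cancel. What remains is a smooth function of $p$, $t$, $z$ and the derivatives of $u$ up to order three, together with terms in the ranges of $\Pi_0$ and $\Pi_1$. So $\mathcal R_t$ is bounded in $C^1$ on $\mathcal O$. Therefore
\[\mathcal T_t(p,u)=D^{-1}L_u^{-1}\mathcal R_t\]
is $\mathfrak G$-invariant and bounded in $C^{4,\alpha}$. It depends continuously on $(t,p,u)$, and for fixed $(t,p)$ it is a smooth map of $u\in C^4$ into $C^{4,\alpha}$. By construction
\begin{equation}\label{eq:T}
L_uD\,(u-\mathcal T_t)=D\mathcal M_t,
\end{equation}
so $u=\mathcal T_t$ if and only if $\mathcal M_t=0$. Finally define $T_t:\mathcal O\to\mathcal E$ by
\[T_t(p,u)=\big(q,\ \mathcal T_t(p,u)\circ R_{p,q}^{-1}\big),\qquad q=\frac{p+\xi_t}{|p+\xi_t|}.\]
This is a homotopy with relatively compact image. Its fixed points are precisely the centered solutions for $\psi_t$ in $\mathcal E$.

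\begin{lemma}\label{lem:index}
$\ind(T_0,\mathcal O)=\chi(V\cap\Sp^{n+1})$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:const} the fixed point set of $T_0$ is $Y=\{(p,1):p\in V\cap\Sp^{n+1}\}$. Let $\mathcal K$ be the derivative of $\mathcal T_0(p,\cdot)$ at $u=1$. It is a compact operator on $C^4(S_p)$.

By \eqref{eq:lin}, the derivative of $\mathcal M_0$ at $u=1$ multiplies spherical harmonics of degree $l$ by
\[\mu_0=-1,\qquad\mu_1=\Phi'(1),\qquad\mu_l=1-\frac{l(l+n-1)}n\quad(l\ge2).\]
All these numbers are negative. Since $L_1=\frac1n\Delta'-1$, linearizing \eqref{eq:T} shows that $I-\mathcal K$ multiplies the harmonics of degree $l$ by
\[\frac{-\mu_l}{1+l(l+n-1)/n}>0.\]
Thus $I-s\mathcal K=(1-s)I+s(I-\mathcal K)$ is injective for $s\in[0,1]$. It is then invertible, uniformly in $s$. Hence there is $\delta>0$ such that
\begin{equation}\label{eq:iso}
u-1=s\,(\mathcal T_0(p,u)-1),\quad\|u-1\|_{C^4}<\delta,\quad s\in[0,1]\qquad\Longrightarrow\qquad u=1.
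\end{equation}
As $\psi_0$ is constant, $\mathcal T_0$ commutes with rotations, and $\delta$ does not depend on $p$.

On $\mathcal O_\delta=\{(p,u)\in\mathcal O:\|u-1\|_{C^4}<\delta\}$ consider
\[T^s(p,u)=\big(q_s,\ (1-s+s\,\mathcal T_0(p,u))\circ R_{p,q_s}^{-1}\big),\qquad q_s=\frac{p+s\xi_0}{|p+s\xi_0|}.\]
At a fixed point we have $q_s=p$, so the rotation is the identity and \eqref{eq:iso} gives $u=1$. Now $T^1=T_0$, while $T^0(p,u)=(p,1)$ is a retraction onto $Y$. The lemma follows from (I1)--(I3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
As $\dim V$ is odd, $V\cap\Sp^{n+1}$ is a sphere of even dimension. By (I2) and Lemma \ref{lem:index}, $\ind(T_1,\mathcal O)=2$. So $T_1$ has a fixed point, and its graph is the required hypersurface.

For (i) take $\mathfrak G$ trivial. For (ii) let $\mathfrak G$ be generated by $g\in O(n+2)$ with $\det g=-1$. The eigenvalue $-1$ of $g$ has odd multiplicity and the nonreal eigenvalues come in pairs. Since $n+2$ is even, the eigenvalue $1$ has odd multiplicity.
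\end{proof}

\section{Nonexistence in even dimensions}

From now on $n=2m-2$ and $f$ satisfies the hypothesis of Theorem \ref{thm:non}. We identify $\R^{n+2}$ with $\C^m$, and write $J$ for multiplication by $\sqrt{-1}$ and $(\cdot,\cdot)$ for the Hermitian product, linear in the first slot. A function on $\Sp^{n+1}$ is called \emph{invariant} if it is constant on the Hopf circles $\theta\mapsto e^{\theta J}X$. Fix $c>0$ and let $r=\arccot c\in(0,\pi/2)$.

\subsection{An obstruction of higher order}

\begin{lemma}\label{lem:flux}
Let $\Sigma$ be closed and strictly convex, and let $\eta=\langle JX,\nu\rangle$. Then
\[\int_\Sigma\Psi\,\eta\,dA=0,\qquad\int_\Sigma H_j\,\eta\,dA=0\quad(0\le j\le n)\]
for every smooth invariant function $\Psi$.
\end{lemma}

\begin{proof}
The vector field $\Psi JX$ is divergence free, which gives the first identity. The parallel hypersurface $X_t=\cos t\,X+\sin t\,\nu$ has normal $\nu_t=-\sin t\,X+\cos t\,\nu$, and $\langle JX_t,\nu_t\rangle=\eta$. Applying the first identity to it with $\Psi=1$, we get
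\[\int_\Sigma\eta\prod_i(\cos t+\kappa_i\sin t)\,dA=0\]
for small $t$. Expanding in powers of $\tan t$ gives the second.
\end{proof}

For small $b\in\R^n$ put $y(b)=f(\one+b)-1=\sigma_1(b)/n+O(|b|^2)$. We set $\sigma_N=0$ for $N>n$.

\begin{lemma}\label{lem:normal}
There are constants $c_1,\dots,c_n$, a polynomial $Q$ in one variable and an integer $N\ge2$ such that
\[Z(b):=\sum_{j=1}^nc_j\sigma_j(b)-Q(y(b))=P(b)+O(|b|^{N+1}),\]
where $P$ is a symmetric homogeneous polynomial of degree $N$ which is not a linear combination of $\sigma_N$ and $\sigma_1^N$.
\end{lemma}

\begin{proof}
Start with $Z_1=\sigma_1/n-y=O(|b|^2)$. Suppose $Z_{N-1}=O(|b|^N)$ has been defined. If its Taylor term of degree $N$ is not in the span of $\sigma_N$ and $\sigma_1^N$, we are done. If that term is $a\sigma_N+a'\sigma_1^N$, put
\[Z_N=Z_{N-1}-a\sigma_N-a'(ny)^N=O(|b|^{N+1}).\]

Assume that this process never stops. Then $\sum_{j=1}^nc_j\sigma_j(b)=Q(y(b))$ as formal power series in $b$, with $c_1=1/n$ and $Q$ a formal series. Write the left side as $\sum_{j=0}^na_jH_j(\lambda)$, where $\lambda=\one+b$. It is not constant, so $a_j\ne0$ for some $j\ge1$. On the line $b=t\one$ we have $y=t$, whence $Q(t)=\sum a_j(1+t)^j$. Therefore
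\[\sum_{j=1}^na_j\big(H_j(\lambda)-f(\lambda)^j\big)\]
vanishes to infinite order at $\one$. The Euler operator $\sum\lambda_i\partial/\partial\lambda_i$ preserves this property and multiplies the $j$th term by $j$. Applying it repeatedly, we see that each term vanishes to infinite order. So $f$ and some $H_j^{1/j}$ have the same Taylor series at $\one$, contrary to the hypothesis.
\end{proof}

We regard $P$ as an $O(n)$-invariant polynomial on symmetric matrices, and write $P(B_1,\dots,B_N)$ for its polarization. For an invariant function $\varphi$ and $p\in\Sp^{n+1}$ put
\[\varphi_p(z)=\varphi(\cos r\,p+\sin r\,z),\qquad\Xi_p(\varphi)=\Pi_1\varphi_p\in p^\perp.\]
If $\Xi_p(\varphi)=0$, let $w$ be the solution on $S_p$ of
\begin{equation}\label{eq:w}
(\Delta'+n)w=n\varphi_p,\qquad\Pi_1w=0,
\end{equation}
and define
\[\mathcal C_p(\varphi)=\int_{S_p}\langle Jp,z\rangle\,P(B[w])\,dz.\]
On the geodesic sphere of radius $r$ about $p$ we have $\eta=\langle Jp,z\rangle$.

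\begin{prop}\label{prop:obs}
Let $\varphi$ be smooth and invariant. Suppose \eqref{eq:main} has a closed strictly convex solution for $\psi=c(1+\epsilon_j\varphi)$, where $\epsilon_j\neq0$ and $\epsilon_j\to0$. Then there is $p\in\Sp^{n+1}$ with $\Xi_p(\varphi)=0$ and $\mathcal C_p(\varphi)=0$.
\end{prop}

\begin{proof}
Let $(p_j,c(1+v_j))$ be the centered solutions. Passing to a subsequence, we have $p_j\to p$, and we identify $S_{p_j}$ with $S_p$ by rotations tending to the identity. By Proposition \ref{prop:C2} and Lemma \ref{lem:const}, $v_j\to0$ in $C^4$. Write $\|\cdot\|$ for the $C^{2,\alpha}$ norm. By \eqref{eq:lin}, \eqref{eq:sys} and $\Phi'(c)\ne0$,
\[(\Delta'+n)v_j=n\epsilon_j\varphi_{p_j}+O\big(\|v_j\|^2+|\epsilon_j|\|v_j\|\big)\ \text{ in }C^\alpha,\qquad\Pi_1v_j=O(\|v_j\|^2).\]
The Schauder estimate gives $\|v_j\|\le C(|\epsilon_j|+\|v_j\|^2)$, so $\|v_j\|=O(|\epsilon_j|)$. Divide the two equations by $\epsilon_j$. Applying $\Pi_1$ to the first shows that $\Xi_p(\varphi)=0$. It then follows that $v_j/\epsilon_j\to w$ in $C^{2,\alpha}$, with $w$ as in \eqref{eq:w}.

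On the $j$th hypersurface $\Sigma_j$ put $b=\kappa/c-\one$. Each $\sigma_l(b)$ is a linear combination of $H_0(\kappa),\dots,H_n(\kappa)$. Also $Q(y(b))=Q(\epsilon_j\varphi)$ is the restriction of an invariant function. By Lemma \ref{lem:flux},
\[\int_{\Sigma_j}Z(b)\,\eta\,dA=0.\]
By \eqref{eq:lin}, $b$ consists of the eigenvalues of $\epsilon_j(B[w]+o(1))$. Dividing by $\epsilon_j^N$ and using Lemma \ref{lem:normal}, we obtain $\mathcal C_p(\varphi)=0$ in the limit.
\end{proof}

\subsection{Independence of the two conditions}

\begin{lemma}\label{lem:Xi}
For invariant $\varphi$, the vector $\Xi_p(\varphi)$ lies in the $n$-dimensional space $\{p,Jp\}^\perp$. Every vector of this space is attained by an invariant quadratic polynomial.
\end{lemma}

\begin{proof}
The first statement is Lemma \ref{lem:flux} on the geodesic sphere. For $a\in\{p,Jp\}^\perp$ take $\varphi(X)=\operatorname{Re}\big[(X,a)\overline{(X,p)}\big]$. Then $\varphi_p$ is the sum of $\sin r\cos r\,\langle a,z\rangle$ and an even function of $z$. So $\Xi_p(\varphi)=\sin r\cos r\;a$.
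\end{proof}

Let $E$ be an $n$-dimensional real vector space, and let
\[\mathcal Z=\{(\xi_1,\dots,\xi_N)\in(E\setminus\{0\})^N:\ \xi_1+\dots+\xi_N=0\}.\]
For an inner product $g$ on $E$, let $\pi^g_\xi$ be the $g$-orthogonal projection onto $\R\xi$. Define $M_g$ on $\mathcal Z$ by
\[M_g(\xi_1,\dots,\xi_N)=P(\pi^g_{\xi_1},\dots,\pi^g_{\xi_N}).\]

\begin{lemma}\label{lem:alg}
If $M_{g_+}=M_{g_-}$, then $g_+$ and $g_-$ are proportional.
\end{lemma}

\begin{proof}
Suppose they are not, and write $M=M_{g_+}=M_{g_-}$. The elements of $SL(E)$ which preserve $M$ form a closed subgroup containing $SO(g_+)$ and $SO(g_-)$. Its Lie algebra strictly contains $\mathfrak{so}(g_+)$, because $\mathfrak{so}(g_-)\ne\mathfrak{so}(g_+)$. The quotient $\mathfrak{sl}(E)/\mathfrak{so}(g_+)$ is the space of trace free symmetric matrices, an irreducible real representation of $SO(g_+)$. So $M$ is invariant under all of $SL(E)$.

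Now use $g_+$ to identify $E$ with $\R^n$. Given a point of $\mathcal Z$, choose a unit vector $e$ which is not orthogonal to any $\xi_k$. Stretch $e$ by the factor $t^{n-1}$ and $e^\perp$ by the factor $t^{-1}$. As $t\to\infty$ all the lines $\R\xi_k$ tend to $\R e$. Hence $M$ is identically equal to the constant $a=P(e\otimes e)=P(1,0,\dots,0)$.

Thus $P'=P-a\sigma_1^N$ satisfies
\begin{equation}\label{eq:null}
P'(\xi_1\otimes\xi_1,\dots,\xi_N\otimes\xi_N)=0
\end{equation}
on $\mathcal Z$, and trivially also when some $\xi_k=0$. By homogeneity in each slot, \eqref{eq:null} holds whenever the $\xi_k$ satisfy a linear relation all of whose coefficients are nonzero. Any linearly dependent $N$-tuple is a limit of such tuples: perturb the coefficients of a relation and solve for one of the vectors. So \eqref{eq:null} holds for all dependent tuples.

Expand $P'(\sum b_ie_i\otimes e_i)$ by multilinearity. The terms with a repeated index vanish by \eqref{eq:null}, and the others have equal coefficients by symmetry. So $P'$ is a multiple of $\sigma_N$. This contradicts Lemma \ref{lem:normal}.
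\end{proof}

\begin{prop}\label{prop:key}
For each $p$ there is a smooth invariant function $\varphi$ with $\Xi_p(\varphi)=0$ and $\mathcal C_p(\varphi)\ne0$.
\end{prop}

\begin{proof}
Suppose not. By polarization,
\begin{equation}\label{eq:pol}
\int_{S_p}\langle Jp,z\rangle\,P(B[w^1],\dots,B[w^N])\,dz=0
\end{equation}
whenever $w^k$ solves \eqref{eq:w} for a smooth invariant $\varphi^k$ with $\Xi_p(\varphi^k)=0$. By multilinearity the $\varphi^k$ may be complex valued.

\emph{Step 1. Two metrics on the space of Hopf circles.}
Let $\pi:\Sp^{n+1}\to\C P^{m-1}$ be the Hopf map, a Riemannian submersion onto a manifold of real dimension $n$. Let $S=\{X:\langle X,p\rangle=\cos r\}$, which we identify with $S_p$ through $X=\cos r\,p+\sin r\,z$. This identification is a homothety.

Fix $\vartheta\in(0,r)$ and a Hopf circle on which $|(X,p)|=\cos r/\cos\vartheta$. It meets $S$ in exactly two points $X_\pm$, determined by $\arg(X_\pm,p)=\pm\vartheta$, and $X_+=e^{2\vartheta J}X_-$. Both intersections are transversal, since $\eta=\langle Jp,z\rangle=\operatorname{Im}(X,p)/\sin r$ is positive at $X_+$ and negative at $X_-$. So for a small coordinate neighborhood $U$ of $\pi(X_+)$, with coordinates $x\in\R^n$, the set $S\cap\pi^{-1}(U)$ consists of two sheets, each mapped diffeomorphically onto $U$. By Lemma \ref{lem:flux}, the measure $\langle Jp,z\rangle\,dz$ on the two sheets pushes forward to $\mu$ and $-\mu$, where $\mu$ is a smooth positive measure on $U$.

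The metrics of the two sheets define two inner products on covectors of $U$, namely
\[g_\pm(\xi,\xi)=|\xi|^2-\xi(\pi_*\nu_\pm)^2.\]
Here $|\cdot|$ is the Fubini--Study norm and $\nu_\pm=(\cos r\,X_\pm-p)/\sin r$ is the normal of $S$. Let $p^h=p-(p,X_+)X_+$, which is nonzero because $|(X_+,p)|<1$. At $X_+$, the horizontal parts of $\nu_+$ and of $e^{2\vartheta J}\nu_-$ are
\[-p^h/\sin r\qquad\text{and}\qquad-e^{2\vartheta J}p^h/\sin r.\]
Since $0<2\vartheta<\pi$, the vectors $\pi_*\nu_+$ and $\pi_*\nu_-$ are linearly independent and have the same length. So at $\pi(X_+)$ the forms $g_+$ and $g_-$ are different and have the same determinant. In particular they are not proportional.

\emph{Step 2. Oscillating test functions.}
Take $E=(\R^n)^*$, a point $(\xi_1,\dots,\xi_N)\in\mathcal Z$ and $\beta\in C_c^\infty(U)$. For large $\tau$ consider the invariant functions
\[\tilde\varphi^k=\big(\beta\,e^{\sqrt{-1}\,\tau\,\xi_k\cdot x}\big)\circ\pi.\]
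On the two sheets the phase $\theta_k=(\xi_k\cdot x)\circ\pi$ has nonzero gradient. Put
\[\tilde w^k=-\frac{n\,\tilde\varphi^k_p}{\tau^2|\nabla'\theta_k|^2},\qquad E_k=\frac{\nabla'\theta_k\otimes\nabla'\theta_k}{|\nabla'\theta_k|^2}.\]
Then, uniformly on $S_p$,
\begin{equation}\label{eq:wkb}
B[\tilde w^k]=n\tilde\varphi^k_pE_k+O(\tau^{-1}),\qquad(\Delta'+n)\tilde w^k=n\tilde\varphi^k_p+O(\tau^{-1}).
\end{equation}
The second relation gives $\Xi_p(\tilde\varphi^k)=O(\tau^{-1})$. By Lemma \ref{lem:Xi} we can subtract from $\tilde\varphi^k$ an invariant quadratic polynomial of size $O(\tau^{-1})$ to obtain $\varphi^k$ with $\Xi_p(\varphi^k)=0$. The corresponding $w^k$ satisfies $(\Delta'+n)(w^k-\tilde w^k)=O(\tau^{-1})$ uniformly. Since $B$ annihilates the kernel of $\Delta'+n$, the $L^N$ estimate \cite[Chapter 9]{GT} yields
\[\|B[w^k]-B[\tilde w^k]\|_{L^N}=O(\tau^{-1}).\]

Insert this and \eqref{eq:wkb} into \eqref{eq:pol}, and use H\"older's inequality. The phases cancel in the product because $\sum\xi_k=0$. Letting $\tau\to\infty$ we find
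\[\int_U\beta^N\,\big(M_{g_+}-M_{g_-}\big)(\xi_1,\dots,\xi_N)\,d\mu=0.\]
As $\beta$ and the point of $\mathcal Z$ are arbitrary, $M_{g_+}=M_{g_-}$ at every point of $U$. This contradicts Step 1 and Lemma \ref{lem:alg}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:non} and Corollary \ref{cor:main}}

\begin{proof}[Proof of Theorem \ref{thm:non}]
Let $W_d$ be the space of restrictions to $\Sp^{n+1}$ of invariant real polynomials of degree at most $2d$. The union of these spaces is uniformly dense in the continuous invariant functions, by the Weierstrass theorem and averaging over the Hopf action. Fix $p_0$. By the $L^N$ estimate, $\mathcal C_{p_0}$ is continuous on $\ker\Xi_{p_0}$ for the uniform norm. Approximate the function given by Proposition \ref{prop:key}, and correct the approximation by a small quadratic polynomial as in Lemma \ref{lem:Xi}. We conclude that for some $d\ge1$ the polynomial $\mathcal C_{p_0}$ does not vanish identically on
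\[Y=W_d\cap\ker\Xi_{p_0}.\]
Its zero set $Y_0\subset Y$ therefore has Lebesgue measure zero in $Y$. By Lemma \ref{lem:Xi}, $\dim Y=\dim W_d-n$.

Call $\varphi\in W_d$ \emph{bad} if $\Xi_p(\varphi)=0$ and $\mathcal C_p(\varphi)=0$ for some $p$. Both conditions are equivariant under $U(m)$. This group acts transitively on $\Sp^{n+1}$, and its center acts trivially on $W_d$. Cover $\C P^{m-1}$ by finitely many coordinate neighborhoods $U_l$ admitting smooth maps $g_l:U_l\to U(m)$ with $\pi(g_l(x)p_0)=x$. Every bad function then lies in the image of $U_l\times Y_0$ under one of the smooth maps
\[U_l\times Y\to W_d,\qquad(x,\varphi)\mapsto\varphi\circ g_l(x)^{-1}.\]
Source and target have the same dimension, so these maps take null sets to null sets. Hence almost every $\varphi\in W_d$ is not bad. For such $\varphi$, Proposition \ref{prop:obs} shows that there is no solution for small $\epsilon\ne0$.

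For the last assertion, let $\psi_j\to\psi$ in $C^2$, with all these functions smooth and positive, and suppose that each $\psi_j$ has a solution. By Proposition \ref{prop:C2} a subsequence of the centered solutions converges in $C^2$ to a $C^{2,\alpha}$ solution of \eqref{eq:sys} for $\psi$, with $u>0$ and $B[u]>0$. This solution is smooth by Schauder theory. So the set of solvable $\psi$ is closed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(a) For odd $n$ apply Theorem \ref{thm:exist}. For even $n$ and $f=H_n^{1/n}$ apply \cite{GLW}. Now let $n$ be even and suppose \eqref{eq:main} is solvable for every $\psi$. By Theorem \ref{thm:non}, $f$ has the same Taylor series at $\one$ as some $H_j^{1/j}$. By analyticity $f=H_j^{1/j}$ in $\Gamma_n^+$, and \eqref{eq:f3} forces $j=n$.

(b) Polarity $\Sigma\mapsto\Sigma^*=-\nu(\Sigma)$ is an involution on closed strictly convex hypersurfaces of $\Sp^{n+1}$, and the principal curvatures of $\Sigma^*$ are $\kappa_i^*=1/\kappa_i$; see \cite{Ger07}. Since $H_k(\kappa)=(H_{n-k}/H_n)(\kappa^*)$, equation \eqref{eq:mink} for $\Sigma$ is equivalent to
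\[(H_n/H_{n-k})^{1/k}(\kappa^*)=\psi(-X^*)^{-1/k}\quad\text{on }\Sigma^*.\]
The curvature function on the left is real analytic and satisfies \eqref{eq:f1}--\eqref{eq:f4}. For $k=n$ it is $H_n^{1/n}$. For $k<n$ it is not, because it stays bounded when one variable tends to infinity and the others are fixed. So (b) follows from (a).
\end{proof}

\end{document}
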